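\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill\rule{2mm}{2mm}\medskip}
\newenvironment{proofof}[1]{\medskip\noindent{\bf Proof of #1.}}{\hfill\rule{2mm}{2mm}\medskip}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\pE{\widetilde{\mathbb{E}}}
\def\bv{{\bf v}}
\def\be{{\bf e}}
\def\eps{\epsilon}
\def\cF{{\cal F}}
\def\cG{{\cal G}}
\def\cS{{\cal S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hardness $2^{(\log N)^{1/2-o(1)}}$ for independent sets in almost
bipartite graphs, and integrality gaps for Vertex Cover against all
hypermetric inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical integrality gaps for {\sc Vertex Cover} are graphs that look
almost bipartite to a semidefinite program, although their independent sets
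are polynomially small. We show that much of this behaviour cannot be avoided
by any efficient algorithm. For every $\gamma>0$ it is quasi-NP-hard to find
an independent set of size $N/2^{(\log N)^{1/2-\gamma}}$ in an $N$-vertex
graph that has two disjoint independent sets, each of size $(1/2-o(1))N$. The
recent proof that factor $2-\eps$ is NP-hard for {\sc Vertex Cover} gives
such a statement for independent sets of size $\delta N$, with $\delta$
fixed. Our reduction also gives unconditional gaps of the same strength
against $2^{(\log N)^{1/2-o(1)}}$ levels of the Lasserre hierarchy, even when
all hypermetric inequalities are added. In particular it proves a conjecture
of Hatami, Magen and Markakis. The analysis replaces variance estimates by an
entropy coupling in Gaussian space.
\end{abstract}

\section{Introduction}

A set of vertices of a graph $G=(V,E)$ is a {\sf vertex cover} if its
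complement is independent. Write $N=|V|$, and let $\alpha(G)$ be the largest
size of an independent set. The standard semidefinite relaxation of
{\sc Vertex Cover} is
\begin{equation}\label{sdp}
\begin{array}{cll}
{\bf Min} & \sum_{i\in V}(1+\bv_0\cdot\bv_i)/2 &\\
{\rm s.t.} & (\bv_i-\bv_0)\cdot(\bv_j-\bv_0)=0 \qquad& \forall\ ij\in E\\
& \|\bv_i\|=1 & \forall\ i\in\{0\}\cup V.
\end{array}
\end{equation}
Kleinberg and Goemans \cite{KG} showed that its integrality gap is $2-o(1)$.
Charikar \cite{Cha} extended this to triangle inequalities on the squared
distances. Hatami, Magen and Markakis \cite{HMM} extended it to pentagonal
inequalities and to the relaxation of Karakostas \cite{Kar}. They also proved
that the relaxation becomes exact if the squared distances are required to
embed isometrically into $\ell_1$, and they asked what happens between these
extremes.

All these gaps use the graphs of Frankl and R\"odl \cite{FR}, and they say
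much more than the ratio $2-o(1)$ records. The relaxation reports an
independent set of size $(1/2-\eps)N$, while in fact
$\alpha(G)\le N^{1-\Omega_\eps(1)}$. This matches the known algorithms
qualitatively: when $\alpha(G)\ge(1/2-\eps)N$, the rounding of
\cite{KMS,AK} finds an independent set of size $N^{1-O(\eps)}$. But the
Frankl--R\"odl graphs are not hard. For fixed $\eps$, a constant level of the
Lasserre hierarchy certifies that $\alpha(G)=o(N)$ \cite{KOTZ}. It is
therefore natural to ask how much of their behaviour is inherent in the
problem.

\paragraph{Independent sets in almost bipartite graphs}
After a long line of work, including \cite{DS,KhMS}, it is now known to be
NP-hard to distinguish $\alpha(G)\ge(1/2-\eps)N$ from $\alpha(G)\le\delta N$
for all {\em fixed} $\eps,\delta>0$ \cite{OAvc}. This also follows from the
Unique Games Theorem \cite{OAug} and the reduction of Khot and Regev
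\cite{KR}. Bansal and Khot \cite{BK} gave the version with two disjoint
independent sets. Polylogarithmic factors for related colouring problems were
obtained from a strengthened $2$-to-$1$ conjecture \cite{DSh}, and factors
$2^{(\log N)^{\Omega(1)}}$ are known for $2$-colourable {\em hypergraphs}
\cite{KS}. Our main result reaches this range for graphs, with exponent
arbitrarily close to $1/2$.

\begin{theorem}\label{thm:hard}
For every $\gamma\in(0,1/2)$ there are $\beta>0$ and a deterministic
quasi-polynomial time reduction from {\sc 3Sat} to graphs $G$ on $N$ vertices
with the following properties.
\begin{itemize}
\item If the formula is satisfiable, then $G$ has two disjoint independent
sets, each of size at least $(1/2-(\log N)^{-\beta})N$.
\item If it is not, then $\alpha(G)<N/2^{(\log N)^{1/2-\gamma}}$.
\end{itemize}
Moreover, the two cases cannot be distinguished in time
$\exp(2^{(\log N)^{1/2-\gamma}})$ unless {\sc 3Sat} formulas of size $n$ can
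be decided in time $2^{n^{o(1)}}$.
\end{theorem}

The only complexity-theoretic inputs are the PCP theorem and parallel
repetition. With constant parameters, the reduction is a short proof of the
factor $2-\eps$ hardness of \cite{OAvc}. We do not reach the polynomial bound
of Frankl and R\"odl; see Section~\ref{sec:conc}.

\paragraph{Integrality gaps and hypermetric inequalities}
A distance $D$ is {\sf hypermetric} if $\sum_{i<j}b_ib_jD(i,j)\le0$ for all
integer vectors $b$ with $\sum_ib_i=1$. This infinite family holds in
$\ell_1$ and contains the triangle and pentagonal inequalities \cite{DL}. It
was conjectured in \cite{HMM} that the gap of SDP (\ref{sdp}) remains
$2-o(1)$ when the whole family is imposed. This was proved for inequalities of
support $O(\sqrt{\log N/\log\log N})$ in \cite{GMT}, and a gap $2-o(1)$ is
known for a similar number of Lov\'asz--Schrijver rounds \cite{GMPT}. For the
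Lasserre hierarchy, gaps $7/6$ and $1.36$ were obtained in \cite{Sch,Tul} by
passing linear equations through hardness reductions. We follow the same
route.

\begin{theorem}\label{thm:gap}
There is an infinite family of graphs with
$\alpha(G)\le N/2^{(\log N)^{1/2-o(1)}}$ for which SDP (\ref{sdp}) has a
solution of value $(1/2+o(1))N$ with the following properties.
\begin{itemize}
\item It extends to a solution of level $k=2^{(\log N)^{1/2-o(1)}}$ of the
Lasserre hierarchy. In particular, under squared distances, any $k$ of the
points $\pm\bv_i$ embed isometrically into $\ell_1$.
\item The squared distances on $\{\pm\bv_i:i\in\{0\}\cup V\}$ satisfy all
hypermetric inequalities.
\end{itemize}
\end{theorem}

\paragraph{The method and its sources}
The frame of our construction is taken from \cite{OAvc}. A vertex consists of
many positions, with an independent Label Cover test between each pair and a
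table of weights at each position. Two vertices are adjacent when their
weights nearly cancel on every consistent labelling. Soundness comes from
lists of labels that do not see the opposite endpoint of a test. In
\cite{OAvc} these lists are extracted from the variance of a Lipschitz
function, which loses a power of the density of the independent set, and the
tables are written out in full.

We make three changes. First, we couple the independent set with its negative
by F\"ollmer's drift \cite{Fol,Leh}. The energy of this drift is only the
logarithm of the inverse density. Second, a table is a clipped linear function
of a list-decodable encoding of the label, so its description is short. Third,
two adjacent vertices may differ completely on a union of a few planes of
positions. A random such union meets any given large set of positions, and
this hides every label whose choice depends on too many tests.

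\section{Preliminaries and notation}

Logarithms are to base $2$, and $\|\cdot\|$ is the Euclidean norm. A
{\sf 3-CSP} $\Phi$ is a list of $M$ constraints, each on three Boolean
variables. Its value is the largest fraction of constraints that can be
satisfied together. By the PCP theorem \cite{AS,ALMSS} there is a constant
$c_0\in(0,1/3]$ such that {\sc 3Sat} reduces in polynomial time to
distinguishing value $1$ from value at most $1-c_0$.

The $R$-fold repeated constraint--variable game of $\Phi$ is a list of
$(3M)^R$ {\sf tests}. A test $e$ has a left endpoint, which is an $R$-tuple of
constraints, and a right endpoint, which consists of one variable from each of
them. Endpoints are labelled from $\Sigma=\{0,1\}^{3R}$, where right labels
are padded. The relation $\pi_e\subseteq\Sigma\times\Sigma$ says that the left
label satisfies its constraints and agrees with the right label. An assignment
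$\sigma$ gives each endpoint $q$ a label $\sigma(q)$, and these labels pass
$e$ whenever $\sigma$ satisfies the constraints of $e$. By Raz's theorem
\cite{Raz} there is $c_1>0$ such that, if $\Phi$ has value at most $1-c_0$,
then no labelling of the endpoints passes more than a $2^{-c_1R}$ fraction of
the tests.

We use the following theorem of F\"ollmer \cite{Fol}; see also \cite{Leh}. For
a bounded measurable function $h$ on a Euclidean space and $0\le\tau<1$, put
$h_\tau(z)=\E\,h(z+\sqrt{1-\tau}\,g)$, where $g$ is a standard Gaussian
vector.

\begin{lemma}[F\"ollmer]\label{lem:fol}
Let $X$ be a standard Brownian motion under a measure $P$, and let $h\ge0$ be
bounded with $\E_Ph(X(1))=1$. Put $u(\tau)=\nabla\ln h_\tau(X(\tau))$. Under
the measure $Q=h(X(1))P$, the process $X(\tau)-\int_0^\tau u(s)\,ds$ is a
standard Brownian motion on $[0,1]$, and
$\E_Q\int_0^1\|u(\tau)\|^2d\tau=2\,\E_Q\ln h(X(1))$.
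\end{lemma}

Two elementary lemmas are proved in the appendix.

\begin{lemma}\label{lem:code}
Let $\Lambda$ be a finite set, and let $m$ and $r>2m(1+\log|\Lambda|)$ be
positive integers. In time $2^{O(r)}$ one can construct unit vectors
$\phi_\lambda\in\{\pm r^{-1/2}\}^r$, $\lambda\in\Lambda$, such that for every
$u\in\R^r$ fewer than $m$ elements $\lambda$ satisfy
$|\ip{u}{\phi_\lambda}|>2\|u\|/\sqrt m$.
\end{lemma}

\begin{lemma}\label{lem:planes}
Let $B$ be the union of $a$ independent uniformly random affine planes in
$\mathbb F_p^3$. A fixed set of at least $2p$ points is disjoint from $B$ with
probability at most $2^{-a}$.
\end{lemma}

\section{The construction}\label{sec:cons}

Both main results follow from one reduction.

\begin{theorem}\label{thm:red}
There is a constant $C$ with the following property. Let $\kappa\ge2$ be an
integer and let $a\ge C\log\kappa$ be a power of two. From a 3-CSP $\Phi$ with
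$M$ constraints one can construct, in time $N^{O(1)}$, a graph $G$ on $N$
vertices such that
\[
\kappa\le\log N\le a^C\kappa(\kappa+\log M),
\]
and the following hold.
\begin{enumerate}
\item[(i)] If $\Phi$ is satisfiable, then $G$ has two disjoint independent
sets, each of size at least $(1/2-C/a)N$.
\item[(ii)] If $\Phi$ has value at most $1-c_0$, then
$\alpha(G)<2^{-\kappa}N$.
\end{enumerate}
\end{theorem}

\subsection{The graph}

Put
\[
p=a^6,\qquad d=p^3,\qquad t=a^2p,\qquad m=400\kappa d^2,\qquad
R=\lceil(5\kappa+6a)/c_1\rceil .
\]
Taking $C$ large ensures that $a$ exceeds any required absolute constant and
that
\begin{equation}\label{abig}
2^a\ge10dm^2.
\end{equation}
Let $J=\mathbb F_p^3$, with an arbitrary linear order. Its $d$ elements are
called {\sf positions}. Let $\cS$ be the family of sets $S=J\setminus B$,
where $B$ is a union of $a$ affine planes, not necessarily distinct. Then
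$|B|\le ap^2$ and $|\cS|\le(2p^3)^a$.

\paragraph{Tests and labels}
Let $\be=(e_{jk})$ assign a test of the $R$-fold game to each unordered pair
of positions. For $j<k$, let $q_{jk}$ be the left endpoint of $e_{jk}$ and
$q_{kj}$ its right endpoint. Thus position $j$ holds the endpoints $q_{jk}$,
$k\ne j$. A {\sf label} for $j$ is an element
$\lambda_j\in\Lambda=\Sigma^{d-1}$, with one entry $\lambda_j(k)$ for each
$k\neq j$. A labelling $(\lambda_j)_{j\in S}$ of a set $S$ is
{\sf consistent} if $(\lambda_j(k),\lambda_k(j))\in\pi_{e_{jk}}$ for all $j<k$
in $S$.

The {\sf view} $\be_S$ consists of the tests $e_{jk}$ with $j,k\in S$ and the
endpoints $q_{jk}$ with $j\in S$, $k\notin S$. It determines which labellings
of $S$ are consistent.

\paragraph{Tables}
Let $r$ be the least perfect square greater than $2m(1+\log|\Lambda|)$, and
take the vectors $\phi_\lambda$ of Lemma~\ref{lem:code}. Let
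$\psi(z)=\max(-1,\min(1,z))$. For $\theta=(\theta_j)_{j\in J}\in(\R^r)^J$, a
set $S\subseteq J$ and a labelling $\lambda$ of $S$, define
\[
Y_S^\theta(\lambda)=\sum_{j\in S}\psi(\ip{\theta_j}{\phi_{\lambda_j}}).
\]

To discretize $\theta$, split $\R$ into $L=(adr)^2$ intervals of equal
standard Gaussian measure. A {\sf cell} is a product of $dr$ such intervals.
It is {\sf regular} if none of them is among the $adr$ outermost intervals on
either side. All but a $2/a$ fraction of the cells are regular.

The Gaussian density at $z$ is at least half the tail probability beyond
$|z|$, so the intervals of a regular cell have length at most $2/(adr)$. Fix a
rational point with $O(\log L)$ bits in each such interval. This gives every
regular cell a representative $\bar\theta$. For $\theta$ in the cell we have
$\|\theta_j-\bar\theta_j\|\le1/d$, and hence
\begin{equation}\label{round}
|Y_S^\theta(\lambda)-Y_S^{\bar\theta}(\lambda)|\le1
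\qquad\mbox{for all $S$ and $\lambda$}.
\end{equation}

\paragraph{Vertices and edges}
A vertex $x$ is a pair consisting of a tuple $\be$ and a cell. A uniformly
random vertex is obtained by choosing $\be$ uniformly and taking the cell of a
standard Gaussian $\theta$. If the cell is regular, we call $x$ regular and
write $Y^x_S$ for $Y_S^{\bar\theta}$.

Two regular vertices $x,x'$ are {\sf opposite} if there is $S\in\cS$ on which
they have the same view and
\[
|Y_S^x(\lambda)+Y_S^{x'}(\lambda)|\le2t
\qquad\mbox{for every consistent labelling $\lambda$ of $S$}.
\]
A vertex is {\sf degenerate} if it is not regular or is opposite to itself.
Two distinct vertices are adjacent in $G$ if they are opposite or one of them
is degenerate.

We have $\log N=\binom d2R\log(3M)+dr\log L$, where $R=O(a\kappa)$,
$r=O(\kappa d^3R)$ and $\log L=O(a)$. This gives the upper bound on $\log N$.
Also $\log N\ge dr>\kappa+1$. An edge is decided in rational arithmetic by
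enumerating $\cS$ and at most $|\Lambda|^d\le2^{dr}$ labellings. The
construction therefore takes time $N^{O(1)}$.

\subsection{Large independent sets}

Let $\sigma$ be any assignment to the variables of $\Phi$. Given $\be$, it
defines labels by $\lambda^\sigma_j(k)=\sigma(q_{jk})$. Say that $\sigma$
{\sf satisfies} $\be$ if it satisfies all the constraints that occur in the
tests of $\be$. Let $I^+(\sigma)$ be the set of regular vertices $x$ whose
tuple is satisfied by $\sigma$ and for which $Y^x_S(\lambda^\sigma)>t$ for all
$S\in\cS$. Define $I^-(\sigma)$ in the same way with
$Y^x_S(\lambda^\sigma)<-t$. The next lemma implies
Theorem~\ref{thm:red}(i).

\begin{lemma}\label{lem:comp}
For every $\sigma$, the sets $I^+(\sigma)$ and $I^-(\sigma)$ are disjoint and
independent. If $\sigma$ satisfies $\be$, then each of them contains at least
a $1/2-O(1/a)$ fraction of the vertices with tuple $\be$.
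\end{lemma}

\begin{proof}
Disjointness is clear. Suppose that $x,x'\in I^+(\sigma)$, possibly equal,
have the same view on $S$. Then $\sigma$ defines the same labelling of $S$ for
both. This labelling is consistent, and
$Y^x_S(\lambda^\sigma)+Y^{x'}_S(\lambda^\sigma)>2t$. So $x$ and $x'$ are not
opposite. Hence $I^+(\sigma)$ has no degenerate vertex and no edge. The same
argument applies to $I^-(\sigma)$.

Fix $\be$ and let $\theta$ be Gaussian. The $d$ terms of
$Y^\theta_J(\lambda^\sigma)$ are independent copies of $\psi(g)$ for a
standard normal $g$. They are symmetric, lie in $[-1,1]$, and have constant
positive variance. By the Berry--Esseen theorem,
$Y^\theta_J(\lambda^\sigma)>2t+1$ with probability
$1/2-O(t/\sqrt d)=1/2-O(1/a)$. By Hoeffding's inequality, the probability that
$|Y^\theta_{J\setminus S}(\lambda^\sigma)|>t$ for some $S\in\cS$ is at most
\[
(2p^3)^a\cdot2\exp\left(-\frac{t^2}{2ap^2}\right)
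=2(2a^{18})^ae^{-a^3/2}\le\frac1a .
\]
If the first event holds, the second fails and the cell is regular, then
(\ref{round}) puts the vertex in $I^+(\sigma)$. Negating $\theta$ gives the
bound for $I^-(\sigma)$.
\end{proof}

\section{Upper bound on the independence number}\label{sec:sound}

We prove Theorem~\ref{thm:red}(ii), beginning with an informal description. A
set $A$ of density $2^{-\kappa}$ changes the Gaussian law of the tables by at
most $\kappa$ bits of entropy. So a random table from $A$ is a Gaussian vector
plus a displacement of length $O(\sqrt\kappa)$. Negating the Gaussian part
produces a second element of $A$. The two elements are opposite unless the
displacements are noticeable at many labels of one consistent labelling.

A displacement is noticeable only at a short list of labels. These labels may
be chosen with knowledge of all the tests, and so may well be consistent. We
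therefore condition only on a view $\be_S$. A label that depends on many tests
is then lost. The remaining labels can be predicted, for most tests, from one
endpoint alone, and such labels are rarely consistent.

\medskip
Assume from now on that $\Phi$ has value at most $1-c_0$. Then no labelling
passes more than a $2^{-5\kappa-6a}$ fraction of the tests. Suppose that $A$
is an independent set of density $\mu\ge2^{-\kappa}$. Since $|A|\ge2$, it has
no degenerate vertex. Let $f(\be,\theta)=1/\mu$ if the vertex containing
$(\be,\theta)$ is in $A$, and $f(\be,\theta)=0$ otherwise.

\subsection{The displacement}

Under the measure $P$, let $\be$ be uniform and let $X=(X_j)_{j\in J}$ be an
independent standard Brownian motion in $(\R^r)^J$. Let $Q=f(\be,X(1))P$.
Then $Q\le2^\kappa P$, and under $Q$ the vertex containing $(\be,X(1))$ lies
in $A$. Define
\[
u(\tau)=(u_j(\tau))_{j\in J}=\nabla\ln f_\tau(\be,X(\tau)),
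\]
where smoothing and differentiation act on the second argument. If
$f(\be,\cdot)$ vanishes, set $u=0$.

Apply Lemma~\ref{lem:fol} for each $\be$, after dividing $f$ by
$\bar f(\be)=\E_P[f\mid\be]$. The quantity $\E_Q\ln\bar f$ is a relative
entropy and so is nonnegative. Hence
\begin{equation}\label{energy}
\E_Q\int_0^1\|u(\tau)\|^2d\tau=2\,\E_Q\ln f-2\,\E_Q\ln\bar f\le2\kappa .
\end{equation}
Put $\rho=2/\sqrt m$, and define the set of {\sf heavy} labels
\[
H_j(\tau)=\{\lambda\in\Lambda:
|\ip{u_j(\tau)}{\phi_\lambda}|>\rho\|u_j(\tau)\|\}.
\]
It is a function of $(\be,X(\tau))$, and $|H_j(\tau)|\le m$ by
Lemma~\ref{lem:code}.

For $S\in\cS$, let $\cF_\tau$ be the $\sigma$-field generated by $\be_S$ and
the path of $X_S=(X_j)_{j\in S}$ up to time $\tau$. For $j\in S$ put
\[
g_j(\lambda)=\int_0^1Q[\lambda\in H_j(\tau)\mid\cF_\tau]\,d\tau .
\]
All conditional expectations below are given by finite sums and Gaussian
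integrals. We use these versions, which are jointly measurable in $\tau$.

\begin{lemma}\label{lem:disp}
Fix $S\in\cS$. Under $Q$ we can write $X_S(1)=w+v$, where $w$ is a standard
Gaussian vector independent of $\be_S$, and
\[
|\ip{v_j}{\phi_\lambda}|\le\Gamma\left(\rho+\sqrt{g_j(\lambda)}\right)
\qquad(j\in S,\ \lambda\in\Lambda)
\]
for a random variable $\Gamma\geq0$ with $\E_Q\Gamma^2\le2\kappa$.
\end{lemma}

\begin{proof}
Let $f^S(\be_S,\theta_S)$ be the average of $f$ over the remaining data. The
law of $(\be_S,X_S)$ under $Q$ has density $f^S(\be_S,X_S(1))$ with respect to
its law under $P$. Apply Lemma~\ref{lem:fol} for each view, again after
normalizing. It gives $X_S(1)=w+v$ with $w$ as claimed and
\[
v=\int_0^1u^S(\tau)\,d\tau,\qquad
u^S(\tau)=\nabla\ln f^S_\tau(\be_S,X_S(\tau)).
\]
We have
$f^S_\tau(\be_S,X_S(\tau))=\E_P[f_\tau(\be,X(\tau))\mid\cF_\tau]$. For
$\tau<1$ the gradient of $f_\tau$ is bounded, so we may differentiate under
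the expectation. For $j\in S$ this gives
\[
u^S_j(\tau)=\frac{\E_P[f_\tau\,u_j(\tau)\mid\cF_\tau]}
{\E_P[f_\tau\mid\cF_\tau]}=\E_Q[u_j(\tau)\mid\cF_\tau].
\]
Now
$|\ip{u_j(\tau)}{\phi_\lambda}|\le\|u(\tau)\|(\rho+1_{\lambda\in H_j(\tau)})$.
Put $\Gamma_\tau^2=\E_Q[\|u(\tau)\|^2\mid\cF_\tau]$. By the conditional
Cauchy--Schwarz inequality,
\[
|\ip{u^S_j(\tau)}{\phi_\lambda}|\le
\Gamma_\tau\left(\rho+Q[\lambda\in H_j(\tau)\mid\cF_\tau]^{1/2}\right).
\]
Integrate over $\tau$ and apply Cauchy--Schwarz again, with
$\Gamma^2=\int_0^1\Gamma_\tau^2\,d\tau$. The bound on $\E_Q\Gamma^2$ is
(\ref{energy}).
\end{proof}

\subsection{Consistent labellings have few exceptional labels}

Call $\lambda$ {\sf exceptional} for $j$ if $g_j(\lambda)\ge\rho^2=4/m$. The
next lemma is the only place where we use the value of $\Phi$.

\begin{lemma}\label{lem:few}
There is $S\in\cS$ such that, with $Q$-probability at least $0.7$, every
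consistent labelling of $S$ has at most $8p$ positions with an exceptional
label.
\end{lemma}

\begin{proof}
Put $\zeta=1/(10dm^22^\kappa)$. By (\ref{abig}), $\zeta\ge2^{-\kappa-a}$. For
distinct $j,k\in J$, let $\cG_{jk}$ be generated by $X$, all the tests other
than $e_{jk}$, and the single endpoint $q_{jk}$. Define
\[
p_{jk}(\lambda,\tau)=P[\lambda\in H_j(\tau)\mid\cG_{jk}],\qquad
K_j(\lambda,\tau)=\{k\ne j:p_{jk}(\lambda,\tau)<\zeta\}.
\]
Thus $K_j(\lambda,\tau)$ lists the positions whose side of a test is needed to
predict that $\lambda$ is heavy. These objects do not depend on $S$, and
$\sum_\lambda p_{jk}(\lambda,\tau)\le m$.

Let $S=J\setminus B$. The event $\lambda\in H_j(\tau)$ is covered by three
cases, where $K=K_j(\lambda,\tau)$:
\[
(1)\ \ |K|\ge2p\mbox{ and }K\cap B=\emptyset;\qquad
(2)\ \ K\cap B\ne\emptyset;\qquad
(3)\ \ |K|<2p .
\]
Define $g^{(i)}_j(\lambda)$ like $g_j(\lambda)$, with the event intersected
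with case $i$. Then $g_j\le g_j^{(1)}+g_j^{(2)}+g_j^{(3)}$.

\medskip\noindent{\bf Case 1.}
At each time there are at most $dm$ heavy pairs $(j,\lambda)$. By
Lemma~\ref{lem:planes}, the average over a random $B$ of
$\E_Q\sum_{j\in S}\sum_\lambda g_j^{(1)}(\lambda)$ is at most
$dm2^{-a}\le1/(10m)$. Fix $B$, and hence $S$, for which this bound holds. By
Markov's inequality, with $Q$-probability at least $0.9$,
\begin{equation}\label{case1}
g_j^{(1)}(\lambda)<1/m\qquad\mbox{for all $j\in S$ and all $\lambda$}.
\end{equation}

\medskip\noindent{\bf Case 2.}
Let $Z_\tau=\E_P[f(\be,X(1))\mid\cF_\tau]$. Every event $\cal E$ satisfies,
$Q$-almost surely,
\begin{equation}\label{change}
Q[{\cal E}\mid\cF_\tau]\le2^\kappa P[{\cal E}\mid\cF_\tau]/Z_\tau .
\end{equation}
Also $\E_Q(1/Z_\tau)=P[Z_\tau>0]\le1$. So with $Q$-probability at least $0.9$,
\begin{equation}\label{Z}
\int_0^1\frac{d\tau}{Z_\tau}\le10 .
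\end{equation}
If $j\in S$ and $k\in B$, then the view $\be_S$ contains only the endpoint
$q_{jk}$ of $e_{jk}$. Hence $\cF_\tau\subseteq\cG_{jk}$, and
\[
P[\lambda\in H_j(\tau),\ k\in K_j(\lambda,\tau)\mid\cF_\tau]
=\E_P[p_{jk}(\lambda,\tau)1_{p_{jk}(\lambda,\tau)<\zeta}\mid\cF_\tau]\le\zeta .
\]
Sum over $k\in B$ and use (\ref{change}). When (\ref{Z}) holds, we get
$g_j^{(2)}(\lambda)\le10d2^\kappa\zeta\le1/m$ for all $j\in S$ and all
$\lambda$.

\medskip\noindent{\bf Case 3.}
For distinct $j,k\in S$ define
\[
b_{jk}(\lambda,\tau)=P[p_{jk}(\lambda,\tau)\ge\zeta\mid\cF_\tau],\qquad
\Pi_{jk}=\left\{\lambda:\int_0^1b_{jk}(\lambda,\tau)\,d\tau\ge\zeta\right\}.
\]
We have $\sum_\lambda b_{jk}(\lambda,\tau)\le m/\zeta$, and so
$|\Pi_{jk}|\le m/\zeta^2$.

We claim that when (\ref{case1}) and (\ref{Z}) hold, an exceptional label
$\lambda$ for $j$ lies in $\Pi_{jk}$ for all but fewer than $4p$ positions
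$k\in S\setminus\{j\}$. By the first two cases, $g^{(3)}_j(\lambda)>2/m$. Let
$g^{(3,k)}_j(\lambda)$ be the part of $g^{(3)}_j(\lambda)$ on which
$k\in K_j(\lambda,\tau)$. Since $|K|<2p$ in this case,
\[
\sum_kg^{(3,k)}_j(\lambda)\le2p\,g_j^{(3)}(\lambda).
\]
Therefore fewer than $4p$ positions $k$ have
$g^{(3,k)}_j(\lambda)>g_j^{(3)}(\lambda)/2$. For any other
$k\in S\setminus\{j\}$, we use (\ref{change}), the inequality
$\min(1,z)\le\sqrt z$, Cauchy--Schwarz and (\ref{Z}) to obtain
\[
\frac1m\le\int_0^1Q[k\notin K_j(\lambda,\tau)\mid\cF_\tau]\,d\tau
\le\int_0^1\left(\frac{2^\kappa b_{jk}(\lambda,\tau)}{Z_\tau}\right)^{1/2}d\tau
\le\left(10\cdot2^\kappa\int_0^1b_{jk}(\lambda,\tau)\,d\tau\right)^{1/2}.
\]
Thus $\lambda\in\Pi_{jk}$, which proves the claim.

\medskip\noindent{\bf Decoding.}
Fix $j<k$ in $S$. The function $p_{jk}$ depends on $e_{jk}$ only through
$q_{jk}$. Under $P$, the test $e_{jk}$ is independent of $X$ and of the other
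tests, and conditioning on $\cF_\tau$ only averages over those other data. So
$\Pi_{jk}$ also depends on $e_{jk}$ only through $q_{jk}$. Likewise,
$\Pi_{kj}$ depends on it only through $q_{kj}$.

Fix $X$ and all tests other than $e_{jk}$, and order $\Lambda$ arbitrarily.
For a pair of indices $(i,i')$, label a left endpoint by the entry
$\lambda(k)$ of the $i$-th element $\lambda$ of its list $\Pi_{jk}$. Label a
right endpoint by the entry $\lambda'(j)$ of the $i'$-th element $\lambda'$ of
its list $\Pi_{kj}$. If a list is too short, use any label. This labelling
passes $e_{jk}$ with probability at most $2^{-5\kappa-6a}$.

Take a union bound over $(i,i')$ and $(j,k)$, and use $Q\le2^\kappa P$. The
$Q$-probability that some $j<k$ in $S$ have $\lambda\in\Pi_{jk}$ and
$\lambda'\in\Pi_{kj}$ with $(\lambda(k),\lambda'(j))\in\pi_{e_{jk}}$ is at
most
\[
2^\kappa d^2\,(m/\zeta^2)^2\,2^{-5\kappa-6a}\le d^2m^22^{-2a}\le0.1 .
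\]

With $Q$-probability at least $0.7$, no such pair exists and both
(\ref{case1}) and (\ref{Z}) hold. Take a consistent labelling of $S$, and let
$T$ be the set of positions with an exceptional label. For each pair $j<k$ in
$T$, either $\lambda_j\notin\Pi_{jk}$ or $\lambda_k\notin\Pi_{kj}$. If $T$ is
nonempty, the claim gives $\binom{|T|}2<4p|T|$. Hence $|T|\le8p$.
\end{proof}

\subsection{Finding an edge}

\begin{proofof}{Theorem~\ref{thm:red}(ii)}
Take $S$ from Lemma~\ref{lem:few}. Call an outcome {\sf good} if the
conclusion of that lemma holds and $\Gamma^2\le20\kappa$. An outcome is good
with $Q$-probability at least $0.6$. In a good outcome, if $\lambda$ is not
exceptional for $j$, then Lemma~\ref{lem:disp} gives
\begin{equation}\label{light}
|\ip{v_j}{\phi_\lambda}|\le2\rho\sqrt{20\kappa}\le1/d .
\end{equation}

Sample a view from its law under $Q$, and sample an independent standard
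Gaussian vector $w_0$. Draw one outcome from $Q$ conditioned on this view and
on $w=w_0$. Draw a second outcome from $Q$ conditioned on the same view and on
$w=-w_0$. Under $Q$ the vector $w$ is symmetric and independent of the view,
so each outcome has law $Q$. With positive probability both are good. Fix such
a pair.

Let $\theta,\theta'$ be the two values of $X(1)$, and let $v,v'$ be the two
displacements. The corresponding vertices $x,x'$ lie in $A$, so they are
regular. They have the same view on $S$, and $\theta_j+\theta'_j=v_j+v'_j$ for
$j\in S$.

Let $\lambda$ be a consistent labelling of $S$. The function $\psi$ is odd,
$1$-Lipschitz and bounded by $1$, so
\[
\left|\psi(\ip{\theta_j}{\phi_{\lambda_j}})+
\psi(\ip{\theta'_j}{\phi_{\lambda_j}})\right|
\le\min\left(2,\,|\ip{v_j+v'_j}{\phi_{\lambda_j}}|\right).
\]
At most $16p$ positions have a label that is exceptional in one of the two
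outcomes. At every other position the right side is at most $2/d$, by
(\ref{light}). Together with (\ref{round}) this gives
\[
|Y^x_S(\lambda)+Y^{x'}_S(\lambda)|\le32p+4\le2t .
\]
So $x$ and $x'$ are opposite. If $x=x'$, then $A$ contains a degenerate
vertex. Otherwise $A$ contains an edge. Both are impossible.
\end{proofof}

\section{Hardness of approximation}

\begin{proofof}{Theorem~\ref{thm:hard}}
Map a formula of size $n$ to a 3-CSP with $M=n^{\Theta(1)}$ constraints by the
PCP theorem. Put $\kappa=\lceil\log M\rceil$ and $\beta=\gamma/(4C)$, and let
$a$ be the least power of two that is at least $C\kappa^{3\beta}$. For large
$n$ we have $a\ge C\log\kappa$, and Theorem~\ref{thm:red} gives a graph with
\[
\log N\le2a^C\kappa^2\le\kappa^{2+\gamma}\le\kappa^3 .
\]
So the reduction runs in quasi-polynomial time. Furthermore,
\[
C/a\le\kappa^{-3\beta}\le(\log N)^{-\beta}
\qquad\mbox{and}\qquad
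(\log N)^{1/2-\gamma}\le\kappa^{1-\gamma}\le\kappa ,
\]
which gives the two cases. A running time of
$\exp(2^{(\log N)^{1/2-\gamma}})$ is at most
$\exp(2^{\kappa^{1-\gamma}})=2^{n^{o(1)}}$.
\end{proofof}

If $\kappa$ and $a$ are constants, then $N=M^{O(1)}$, and we recover the
NP-hardness results for fixed $\eps$ and $\delta$.

\section{Integrality gaps against stronger semidefinite formulations}

A {\sf pseudo-expectation of level $k$} on $\{0,1\}^n$ is a linear functional
$\pE$ on functions of degree at most $2k$, such that $\pE1=1$ and
$\pE h^2\ge0$ whenever $h$ has degree at most $k$. A nonnegative function of
$k$ variables is such a square. So on any $k$ variables, $\pE$ is the
expectation of a true distribution.

A level $k$ Lasserre solution for a graph is a pseudo-expectation on
indicators $(y_i)_{i\in V}$ of an independent set, with $\pE[hy_iy_j]=0$ for
every edge $ij$ and every $h$ of degree at most $2k-2$. Put $x_0=1$ and
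$x_i=1-2y_i$. Vectors with $\bv_i\cdot\bv_j=\pE x_ix_j$ form a solution of SDP
(\ref{sdp}) of value $N-\sum_i\pE y_i$. The local distributions give the
isometric embeddings of $k$-point subsets into $\ell_1$.

We use the theorem of Grigoriev \cite{Gri} and Schoenebeck \cite{Sch}. For all
large $n$ there is a system $\Phi$ of $\Theta(n)$ linear equations modulo $2$
in $n$ variables, with three variables in each equation, that has value at
most $2/3$ and admits a pseudo-expectation of level $\Omega(n)$ under which
every equation holds with probability $1$.

\begin{proofof}{Theorem~\ref{thm:gap}}
Apply Theorem~\ref{thm:red} to this system, with $\kappa=\lceil\log n\rceil$
and $a=\Theta(\log\log n)$. Then $\log N\le(\log n)^{2+o(1)}$. Hence
$\kappa\geq(\log N)^{1/2-o(1)}$, which gives the bound on $\alpha(G)$.

\medskip\noindent{\bf The Lasserre solution.}
For a vertex $i$, let $y_i(\sigma)$ be the indicator of $i\in I^+(\sigma)$. It
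depends only on the variables in the tests of $i$, of which there are at most
$3Rd^2$. Substituting these functions gives a pseudo-expectation $\pE$ on the
$y_i$ of level
\[
k=\Omega(n/(Rd^2))\ge2^{(\log N)^{1/2-o(1)}}.
\]
By Lemma~\ref{lem:comp}, $y_iy_j$ vanishes identically for every edge $ij$.

Fix a tuple $\be$. The local distribution on its variables is supported on
assignments that satisfy $\be$. By Lemma~\ref{lem:comp} again, the average of
$\pE y_i$ over the vertices with tuple $\be$ is at least $1/2-O(1/a)$. Hence
$\sum_i\pE y_i\ge(1/2-O(1/a))N$.

\medskip\noindent{\bf Adding noise.}
Put $\eta=1/a$ and $V'=\{i:\pE y_i\ge\eta\}$. Let $z_i$ be independent random
bits, with $z_i=0$ for $i\notin V'$ and $\Pr[z_i=1]=1-\eta$ for $i\in V'$.
Define
\[
\pE'h=\E_z\,\pE\,h\big((z_iy_i)_{i\in V}\big).
\]
This is again a Lasserre solution of level $k$, and
$\sum_i\pE'y_i\ge(1/2-O(1/a))N$. Let $\bv_i$ be its vectors. Their value in
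SDP (\ref{sdp}) is at most $(1/2+o(1))N$, and every feasible solution of this
value or less gives the required gap.

\medskip\noindent{\bf Hypermetric inequalities.}
For unit vectors $\bv_i$ and integers $b_i$ with sum $1$, we have
\[
\sum_{i<j}b_ib_j\|\bv_i-\bv_j\|^2=1-\Big\|\sum_ib_i\bv_i\Big\|^2 .
\]
Replacing some vectors by their negatives does not change the parity of the
sum of the coefficients. So it is enough to prove $\|\sum_ib_i\bv_i\|^2\ge1$
whenever the integers $b_i$, $i\in\{0\}\cup V$, have an odd sum $2s+1$. This
is the inequality
\begin{equation}\label{hyp}
\pE'\Big(\sum_{i\in V'}b_iy_i-s-\frac12\Big)^2\ge\frac14 .
\end{equation}
Let $\ell$ be the number of $i\in V'$ with $b_i\ne0$. If $\ell\le a^2$, then
$\ell\le k$. The left side of (\ref{hyp}) is then the second moment of a true
random variable with values in $\mathbb Z+1/2$, so the inequality holds. If
$\ell>a^2$, averaging over $z$ shows that the left side equals
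\[
\pE\Big((1-\eta)\sum_{i\in V'}b_iy_i-s-\frac12\Big)^2
+\eta(1-\eta)\sum_{i\in V'}b_i^2\,\pE y_i
\ \ge\ \eta^2(1-\eta)\ell\ \ge\ \frac14 .
\]

It remains to note that the value is also at least $(1/2-o(1))N$. For any
$\sigma$, the events defining $I^+(\sigma)$ and $I^-(\sigma)$ are disjoint. By
Lemma~\ref{lem:comp}, $I^+(\sigma)$ therefore contains at most a $1/2+O(1/a)$
fraction of the vertices with any given tuple, and so
$\sum_i\pE'y_i\le(1/2+O(1/a))N$.
\end{proofof}

The graphs of Theorem~\ref{thm:gap} have minimum vertex cover $(1-o(1))N$. So
the hypermetric strengthening of SDP (\ref{sdp}) has integrality gap
$2-o(1)$, as conjectured in \cite{HMM}.

\section{Conclusion}\label{sec:conc}

Isometric embeddability into $\ell_1$ makes the {\sc Vertex Cover} relaxation
exact \cite{HMM}. We have seen that embeddability of all subsets of size
$2^{(\log N)^{1/2-o(1)}}$, together with all hypermetric inequalities, leaves
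it wrong about the independence number by a factor
$2^{(\log N)^{1/2-o(1)}}$. Unless NP has quasi-polynomial time algorithms, no
efficient method does essentially better on almost bipartite graphs.

Two questions remain. (i) Can the exponent $1/2$ be raised? In our
construction a label must carry about $\kappa$ bits, and a table needs about
$\kappa$ coordinates for each of these bits. This is the source of the term
$\kappa^2$ in $\log N$. We do not know whether the truth is closer to our
bound or to the polynomial loss of the known algorithms. (ii) Does a similar
bound hold for $3$-colourable graphs? Our independent sets miss the vertices
whose sums fall near zero, and the construction gives no way to colour these
vertices.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:code}}

Suppose that $m$ distinct elements $\lambda_1,\dots,\lambda_m$ satisfy the
inequality for some $u$. With suitable signs $s_i$, we then have
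$\|\sum_is_i\phi_{\lambda_i}\|>2\sqrt m$. So it is enough to exclude this
event for each of the at most $(2|\Lambda|)^m$ signed $m$-sets.

Choose all entries of the $\phi_\lambda$ independently and uniformly. For a
fixed signed set,
\[
\Big\|\sum_is_i\phi_{\lambda_i}\Big\|^2=\frac1r\sum_{k=1}^rW_k^2,
\]
where the $W_k$ are independent sums of $m$ random signs. With $g$ a standard
normal variable,
\[
\E\,e^{W_k^2/(4m)}=\E\,e^{gW_k/\sqrt{2m}}\le\E\,e^{g^2/4}=\sqrt2 .
\]
Hence $\Pr[\sum_kW_k^2>4mr]\le(\sqrt2/e)^r\le2^{-r/2}$. The expected number of
bad signed sets is at most $(2|\Lambda|)^m2^{-r/2}<1$.

Now fix the $r|\Lambda|$ entries one at a time, without increasing the
conditional expectation of this number. For each signed set, the conditional
law of the integer $\sum_kW_k^2$ can be computed exactly by convolution, in
time polynomial in $r$. The total time is $2^{O(r)}$.
\hfill\rule{2mm}{2mm}

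\subsection{Proof of Lemma~\ref{lem:planes}}

There are $p(p^2+p+1)$ affine planes. A given point lies on a random plane
with probability $1/p$. Two given distinct points lie on it with probability
\[
\frac{p+1}{p(p^2+p+1)}\le\frac1{p^2}.
\]
So the number of points of a set $K$ on a random plane has mean $|K|/p$ and
variance at most $|K|/p$. If $|K|\ge2p$, Chebyshev's inequality shows that the
plane misses $K$ with probability at most $p/|K|\le1/2$. The $a$ planes are
independent, and the lemma follows.
\hfill\rule{2mm}{2mm}

\end{document}
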